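# Almost global existence for α-SQG sharp fronts near the disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider α-SQG patches whose boundary is ε-close to the unit circle in a Sobolev space. For every α ∈ (0,2), including the SQG case α = 1, we prove that the solution exists and stays O(ε)-close to the circle for a time of order ε⁻³. For all α outside a set of Hausdorff dimension zero, we prove the same for a time of order $\varepsilon^{-N}$, for every $N$. No symmetry of the data is assumed. The best previous lifespan was ε⁻², for α ≠ 1.

## 1. Introduction

Let $0<\alpha<2$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. A sharp front, or patch, is a solution of the α-SQG equation
$$\partial_t\theta+\nabla^\perp|D|^{\alpha-2}\theta\cdot\nabla\theta=0$$
that is the indicator function of a moving domain. Its boundary, parametrized counterclockwise by $z(t,\cdot):\mathbb T\to\mathbb C$, moves along the inner normal $iz'/|z'|$ with speed
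$$
\mathcal V(x)=\frac{c_\alpha}{2\pi|z'(x)|}\int_{\mathbb T}\frac{\operatorname{Im}\big(z'(x)\overline{z'(y)}\big)}{|z(x)-z(y)|^\alpha}\,dy,
\qquad c_\alpha=\frac{\Gamma(\alpha/2)}{2^{1-\alpha}\Gamma(1-\alpha/2)}. \tag{1}
$$
The opposite sign convention only reverses time. For a radial graph $Z=(1+h(t,x))e^{ix}$, this law reads
$$
-(1+h)\,\partial_th=\frac{c_\alpha}{2\pi}\int_{\mathbb T}\frac{\operatorname{Im}\big(Z'(x)\overline{Z'(y)}\big)}{|Z(x)-Z(y)|^\alpha}\,dy. \tag{2}
$$
This is the equation studied in [1, 2]. The disk $h=0$ is stationary.

### Previous results

For the local theory, see [3, 4] and the recent paper [5]. For general data of size ε in $H^s$, with $s$ large, the best results known to us are the following.

* Berti, Cuccagna, Gancedo and Scrobogna [1] proved a lifespan $c\varepsilon^{-2}$ for $1<\alpha<2$.
* Montalto, Murgante and Scrobogna [2] proved a lifespan $c\varepsilon^{-2}$ for $0<\alpha<1$.

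Both proofs use paradifferential reductions in which the number of steps diverges as α → 1. Neither covers α = 1.

Global solutions are known for special data near the disk, such as the quasi-periodic solutions of [6, 7]. They are also known for localized perturbations of a flat front [8], where dispersive decay is available. Lifespans $\varepsilon^{-N}$ for all $N$, called almost global existence, are known for water waves and vortex sheets with surface tension [9, 10, 11].

### The new result

**Theorem 1.** *There is a set $\mathcal N\subset(0,2)$ of Hausdorff dimension zero with the following property. Assume that either*

**(a)** *$\alpha\in(0,2)$ is arbitrary and $N=3$, or*

**(b)** *$\alpha\in(0,2)\setminus\mathcal N$ and $N\ge3$ is an arbitrary integer.*

*Then there is $s_*=s_*(\alpha,N)$ such that for every real $s\ge s_*$ there are $\varepsilon_0,c,C>0$ for which the following holds. If $h_0\in H^s(\mathbb T;\mathbb R)$ and $\|h_0\|_{H^s}\le\varepsilon\le\varepsilon_0$, then (2) has a unique classical solution with $h(0)=h_0$ and*
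$$
h\in C([-T,T];H^s),\qquad T=c\,\varepsilon^{-N}.
$$
*It satisfies $\|h(t)\|_{H^s}\le C\varepsilon$ for $|t|\le T$. In case (a) one can take $s_*=11$.*

Part (a) raises the exponent of [1, 2] from 2 to 3, includes SQG, and has an explicit regularity threshold independent of α. Part (b) gives almost global existence. Theorem 2 below also shows that the Fourier amplitudes of the curvature are almost conserved.

### Method

The proof uses no paradifferential calculus. It has three ingredients.

1. We take the curvature, as a function of normalized arclength, as the unknown, and we rescale time by a power of the length. For all α, the nonlinearity is then a transport term plus a term of order zero. Such variables were used for interfaces in [12] and in the local theory of patches in [3, 13].
2. We write each small divisor as a Laplace transform, in α, of a function with few sign changes. This gives Diophantine bounds at all orders. The use of α as a parameter appears in [6], and the use of convexity to exclude three-wave resonances appears in [1].
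3. We correct the Sobolev norm by multilinear forms that lose no derivatives. Reversibility makes the resonant terms vanish. This follows the modified energy methods of [14, 15, 16] and the use of reversibility in [9, 15]. As in [17], all losses fall on the third largest frequency.

### Notation

We write $u=\sum\hat u_ne^{inx}$, $\langle n\rangle=\max(1,|n|)$ and $\|u\|_s^2=\sum\langle n\rangle^{2s}|\hat u_n|^2$. The space $H^s_0$ consists of the real functions in $H^s$ with zero mean. The operator $\Pi$ removes the mean, $\partial_x^{-1}f$ is the zero-mean primitive of $\Pi f$, and $D=-i\partial_x$.

For a tuple $j=(j_1,\dots,j_p)$ of integers, possibly empty, we set
$$
\sigma(j)=\sum j_l,\qquad \langle j\rangle=\max(1,|j_1|,\dots,|j_p|),\qquad \hat u_j=\prod\hat u_{j_l}.
$$
A tuple is *paired* if it is a permutation of some $(n_1,-n_1,\dots,n_q,-n_q)$. It is *admissible* if it has no zero entry and is not paired.

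The symbol $\Delta$ denotes the forward difference in the variable $n$. Implicit constants may depend on α, $s$, degrees of homogeneity and numbers of differences. They never depend on frequencies or on $u$.

## 2. The curvature equation

### 2.1. Derivation

Let $Y=[-3\pi/2,3\pi/2]$. Fix a real, even, smooth function η, supported in the interior of $Y$, with $\sum_m\eta(y+2\pi m)=1$. For small real $u\in C^2(\mathbb T)$ and $y\in Y$, define
$$
\psi(x,y)=\int_0^y(1+u(x+y'))\,dy',\qquad w(x,y)=\int_0^ye^{i\psi(x,y')}dy',
$$
$$
U(u)=-\int\eta(y)\frac{\sin\psi}{|w|^\alpha}\,dy,\qquad W(u)=\partial_x^{-1}\big((1+u)U(u)\big). \tag{3}
$$

Consider a family of simple closed curves parametrized with constant speed:
$$
z_x=\lambda(t)e^{i\phi},\qquad \phi_x=1+u.
$$
The length is $2\pi\lambda$, the curvature is $(1+u)/\lambda$, and $u$ has zero mean. Moreover,
$$\psi=\phi(x+y)-\phi(x),\qquad z(x+y)-z(x)=z_x(x)\,w(x,y).$$
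Hence $\sin\psi/|w|^\alpha$ is periodic in $y$, and $\mathcal V=\frac{c_\alpha}{2\pi}\lambda^{1-\alpha}U(u)$.

Introduce a new time by $d\tau=\frac{c_\alpha}{2\pi}\lambda^{-\alpha}dt$. The curves move according to (1) if and only if $z_\tau=(\widetilde W+iU)z_x$ for some real periodic function $\widetilde W$. After a time-dependent translation of $x$, we may assume that $\widetilde W$ has zero mean.

Differentiating in $x$ gives $\lambda_\tau/\lambda=\widetilde W_x-(1+u)U$. The left side is independent of $x$, so $\widetilde W=W(u)$. We obtain
$$
\frac{\lambda_\tau}{\lambda}=W_x-(1+u)U,\qquad \phi_\tau=U_x+(1+u)W,\qquad z_\tau=(W+iU)\lambda e^{i\phi}. \tag{4}
$$
In particular, $u$ solves the closed equation
$$
u_\tau=X(u):=\partial_x\big(U_x+(1+u)W\big). \tag{5}
$$

We study (5) for all small zero-mean $u$, whether or not $u$ comes from a closed curve.

**Theorem 2.** *Let α and $N$ be as in Theorem 1. There is $s_0\ge9$, equal to 9 in case (a), such that for every $s\ge s_0$ there are $\varepsilon_0,c,C>0$ for which the following holds. If $u^0\in H^s_0$ and $\|u^0\|_{s_0}\le\varepsilon\le\varepsilon_0$, then (5) has a solution $u\in C([-T,T];H_0^s)$ with $u(0)=u^0$ and $T=c\varepsilon^{-N}$. It satisfies*
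$$
\|u(\tau)\|_{s_0}\le2\varepsilon,\qquad \|u(\tau)\|_s\le2\|u^0\|_s,
$$
$$
\sum_n\langle n\rangle^{2s-N}\Big||\hat u_n(\tau)|^2-|\hat u_n(0)|^2\Big|\le C(\varepsilon+\varepsilon^N|\tau|)\,\|u^0\|_s^2 .
$$

Equation (5) is reversible. Indeed, let $Su(x)=u(-x)$. Replacing $u$ by $Su$ turns $\psi(x,y)$ into $-\psi(-x,-y)$ and $|w(x,y)|$ into $|w(-x,-y)|$. Thus $U(Su)=-SU(u)$ and $W(Su)=SW(u)$, so
$$
X(Su)=-SX(u). \tag{6}
$$

### 2.2. Structure of the nonlinearity

Let $\mathcal B$ be the class of series
$$
B(u)=\sum_{q\ge0}B_q(u),\qquad B_q(u)=\sum_{j\in\mathbb Z^q}b_q(j)\,\hat u_j\,e^{i\sigma(j)x},
$$
whose coefficients satisfy
$$
|b_q(j)|\le C^{q+1},\qquad |\Delta^\ell b_q(n,k)|\le C_{q,\ell}\,\langle k\rangle^\ell\langle n\rangle^{-\ell}\quad(\ell\ge0). \tag{7}
$$
Here $n$ is any one of the entries of $j$, and $k$ is the tuple of the other entries. Symmetrizing $b_q$ preserves (7).

The class $\mathcal B$ is an algebra containing $1$ and $u$. It is stable under $\Pi$ and $\partial_x^{-1}$. Indeed, these operators multiply $b_q$ by $m(n+\sigma(k))$, where $|\Delta^\ell m(n)|\lesssim\langle n\rangle^{-\ell}$, and we have $\langle n+\sigma(k)\rangle^{-1}\lesssim\langle k\rangle/\langle n\rangle$.

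We have $\sum|\hat u_n|\le3\|u\|_1$ and $\langle\sigma(j)\rangle^s\le q^s\sum_l\langle j_l\rangle^s$. By Young's inequality, each $B\in\mathcal B$ therefore satisfies
$$
\|B_{\ge q}(u)\|_s\lesssim\|u\|_1^{q-1}\|u\|_s\quad(q\ge1,\ s\ge0),\qquad \|B(u)-B(v)\|_0\lesssim\|u-v\|_0 . \tag{8}
$$
Here $B_{\ge q}=\sum_{q'\ge q}B_{q'}$, and $u,v$ lie in a small ball of $H^1$ whose radius is independent of $s$. On that ball, $B$ is also continuous from $H^s$ to $H^s$.

**Proposition 3.** *For real zero-mean $u\in C^2$ that are small in $H^1$,*
$$
X(u)=i\omega(D)u+V(u)u_x+B(u),\qquad \omega(n)=n\int_{-\pi}^{\pi}\frac{\cos y-\cos ny}{|2\sin(y/2)|^\alpha}\,dy, \tag{9}
$$
*where $V=\sum_{q\ge1}V_q$ and $B=\sum_{q\ge2}B_q$ belong to $\mathcal B$ and are real valued.*

**Proof.** *Step 1: an algebra of kernels.* Let $\mathcal K$ be the class of series
$$
K(u;x,y)=\sum_{q\ge0}\sum_{j\in\mathbb Z^q}K_q(j,y)\,\hat u_j\,e^{i\sigma(j)x},\qquad y\in Y,
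$$
such that $|K_q|\le C^{q+1}$ and each $K_q$ is a finite sum of terms
$$
\int_{[0,1]^d}a(\theta,y)\,e^{iy\,t(\theta)\cdot j}\,d\theta. \tag{10}
$$
Here $d\ge0$, the function $a$ is smooth on $[0,1]^d\times Y$, and $t:[0,1]^d\to[0,1]^q$ is continuous. This class has three closure properties.

* It is an algebra containing $u(x)$, $u(x+y)$ and all smooth functions of $y$.
* Integration from $0$ to $y$ maps $y^m\mathcal K$ into $y^{m+1}\mathcal K$, by the substitution $y'=\theta y$.
* If $K\in\mathcal K$ and $f$ is holomorphic near $K_0(Y)$, then $f(K)\in\mathcal K$. To see this, expand $f(K)=\sum_m f^{(m)}(K_0)(K-K_0)^m/m!$. Each degree receives finitely many terms, and Cauchy's estimates give the geometric bound.

*Step 2: integration in $y$.* Let χ be smooth and supported in the interior of $Y$. We claim that
$$
K\in y\mathcal K\quad\Longrightarrow\quad\int\chi(y)|y|^{-\alpha}K\,dy\in\mathcal B. \tag{11}
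$$
The first bound in (7) holds because $|y|^{1-\alpha}$ is integrable.

For the second bound, note that a term (10) of $K/y$ contributes $\int I_\theta(t(\theta)\cdot j)\,d\theta$, where
$$
I_\theta(\xi)=\int f_\theta(y)e^{iy\xi}dy,\qquad f_\theta=\chi(y)\,y|y|^{-\alpha}a(\theta,y).
$$
The functions $y^\ell f_\theta$ are bounded in $W^{\ell,1}(\mathbb R)$ uniformly in θ. Hence $|I_\theta^{(\ell)}(\xi)|\lesssim\langle\xi\rangle^{-\ell}$. For $t_1\in[0,1]$ and $|r|\lesssim\langle k\rangle$, it follows that
$$
|\partial_n^\ell I_\theta(t_1n+r)|\lesssim t_1^\ell\langle t_1n\rangle^{-\ell}\langle k\rangle^\ell\le\langle n\rangle^{-\ell}\langle k\rangle^\ell .
$$
This proves (11).

*Step 3: the chord length.* Since $\psi\in y\mathcal K$, we have $\sin\psi\in y\mathcal K$ and $\cos\psi\in1+y^2\mathcal K$. The derivatives $\psi_x=u(x+y)-u(x)$ and $\psi_y=1+u(x+y)$ belong to $\mathcal K$. Writing $w=w_1+iw_2$, we get
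$$
w_1\in y+y^3\mathcal K,\qquad w_2\in y^2\mathcal K,\qquad w_x=e^{i\psi}-1-i(1+u(x))w .
$$
In particular, $\partial_xw_1,\partial_xw_2\in y\mathcal K$. Therefore $\rho=|w|^2\in y^2+y^4\mathcal K$ satisfies
$$
\begin{aligned}
\rho_y&=2(w_1\cos\psi+w_2\sin\psi)\in2y+y^3\mathcal K,\\
\rho_x&=2\big(w_1(\cos\psi-1)+w_2\sin\psi\big)\in y^3\mathcal K,\\
\rho_{xx}&=2\big(\partial_xw_1(\cos\psi-1)+\partial_xw_2\sin\psi+\psi_x(w_2\cos\psi-w_1\sin\psi)\big)\in y^2\mathcal K.
\end{aligned}
$$
Thus $Q=\rho/y^2$ satisfies
$$
Q\in1+y^2\mathcal K,\qquad Q_x,\,Q_y\in y\mathcal K,\qquad Q_{xx}\in\mathcal K. \tag{12}
$$
Its term of degree zero is $(2\sin(y/2)/y)^2$, which is positive on $Y$. By Step 1 and the chain rule, $G=Q^{-\alpha/2}$ also satisfies (12).

*Step 4: the decomposition.* We have $U=-\int\eta|y|^{-\alpha}G\sin\psi\,dy$. Hence $U,W\in\mathcal B$ by (11).

Put $A=G\cos\psi-1$. Then $A\in y^2\mathcal K$ and $A_y\in y\mathcal K$. Moreover,
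$$
\partial_x^2(G\sin\psi)=(1+A)\big(u'(x+y)-u'(x)\big)+H,
$$
where
$$
H=G_{xx}\sin\psi+2G_x\psi_x\cos\psi-G\psi_x^2\sin\psi\in y\mathcal K.
$$
Both terms are $O(|y|)$, so we may differentiate twice under the integral sign. Integrating the term $A\,u'(x+y)$ by parts in $y$ gives
$$
\begin{aligned}
U_{xx}={}&-\int\eta|y|^{-\alpha}\big(u'(x+y)-u'(x)\big)dy+u'(x)\int\eta|y|^{-\alpha}A\,dy\\
&+\int|y|^{-\alpha}\Big[\big(\eta'A+\eta A_y-\alpha\eta A/y\big)u(x+y)-\eta H\Big]dy .
\end{aligned}
$$
The first integral is linear in $u$. The other two integrals belong to $\mathcal B$ by (11). Finally,
$$
X=U_{xx}+Wu_x+(1+u)\,\Pi\big((1+u)U\big),
$$
and $U(0)=0$ by oddness. This proves (9), except for the identification of the linear part.

*Step 5: the linear part.* The linear part of $X$ is $(\partial_x^2+1)U_1$, where $U_1$ is a Fourier multiplier. It therefore vanishes on the modes $\pm1$, as does ω.

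For the other modes, take $u=b''+b$ with $b=a'$, where $a$ is a real trigonometric polynomial. Write $\delta a=a(x+y)-a(x)$, and similarly for other functions. Put $\rho_0(y)=2-2\cos y$.

The linear part of ψ is $\delta(b'+a)$. Since $i(b'+a)e^{ix}=((a+ib)e^{ix})'$, the linear part of ρ is
$$
2\operatorname{Re}\Big[\delta\big((a+ib)e^{ix}\big)\,\overline{\delta(-ie^{ix})}\Big]=\rho_0'\,\delta a-\rho_0\,\big(b(x+y)+b(x)\big).
$$
These expressions are periodic in $y$, so the cutoff η can be removed. With the odd function $f=\rho_0^{-\alpha/2}\sin y$, we obtain
$$
U_1=-\int_{-\pi}^\pi\Big[f'\,\delta a+\rho_0^{-\alpha/2}\cos y\;\delta b'+\tfrac\alpha2f\,\big(b(x+y)+b(x)\big)\Big]dy.
$$
Now $\int f'\delta a\,dy=-\int f\,b(x+y)\,dy$, and $(1-\frac\alpha2)f=\partial_y\big((1-\cos y)\rho_0^{-\alpha/2}\big)$. A second integration by parts gives
$$
U_1=-\int_{-\pi}^\pi\rho_0^{-\alpha/2}\big(b'(x+y)-\cos y\;b'(x)\big)dy=i\omega(D)b .
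$$
Hence $(\partial_x^2+1)U_1=i\omega(D)u$. ∎

For $q\ge2$, let $X_q(j)$ be the symmetric Fourier coefficient of $V_{q-1}(u)u_x+B_q(u)$. Let $v_{q-1}$ be the symmetric coefficient of $V_{q-1}$. By (7),
$$
X_q(n,k)=\frac iq\,n\,v_{q-1}(k)+r_q(n,k),\qquad |v_{q-1}|\lesssim1,\qquad|\Delta^\ell r_q|\lesssim\langle k\rangle^{1+\ell}\langle n\rangle^{-\ell}. \tag{13}
$$
In particular, $|X_q(j)|\lesssim\langle j\rangle$. By (6),
$$
X_q(-j)=-X_q(j)\quad\text{if $j$ has no zero entry.} \tag{14}
$$

## 3. The frequencies

Put $g(r)=(2\sinh(r/2))^{-\alpha}$ and $\gamma=2\sin(\pi\alpha/2)>0$.

**Lemma 4.** *The function ω on $\mathbb Z$ is the restriction of the odd $C^1$ function*
$$
\omega(\xi)=\gamma\,\xi\int_0^\infty\big(e^{-r}-e^{-|\xi|r}\big)g(r)\,dr. \tag{15}
$$
*For $\xi>0$ this function is smooth, and*
$$
\omega''(\xi)\asymp\langle\xi\rangle^{\alpha-2},\qquad|\omega^{(\ell)}(\xi)|\lesssim\langle\xi\rangle^{\alpha-\ell}\quad(\ell\ge2). \tag{16}
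$$

**Proof.** Let $0<\alpha<1$ and $n\ge1$. The classical formula for the Fourier coefficients of a power of the sine, the reflection formula and Euler's beta integral give
$$
\begin{aligned}
\int_{-\pi}^\pi\frac{\cos ny\,dy}{|2\sin(y/2)|^\alpha}
&=\frac{2\pi(-1)^n\,\Gamma(1-\alpha)}{\Gamma(1-\frac\alpha2+n)\,\Gamma(1-\frac\alpha2-n)}\\
&=\gamma\,\frac{\Gamma(1-\alpha)\,\Gamma(n+\frac\alpha2)}{\Gamma(n+1-\frac\alpha2)}
=\gamma\int_0^\infty e^{-nr}g(r)\,dr .
\end{aligned}
$$
This proves (15) at the integers for α < 1. Both sides are analytic in $0<\operatorname{Re}\alpha<2$, so the identity holds for all $\alpha\in(0,2)$.

Since $g$ decays exponentially, (15) is smooth on $[0,\infty)$. There we have
$$
\omega''(\xi)=\gamma\int_0^\infty\partial_r\big(r^2e^{-\xi r}\big)\,g\,dr=\gamma\int_0^\infty r^2e^{-\xi r}(-g')\,dr.
$$
The function $-g'$ is positive, comparable to $r^{-1-\alpha}$ on $(0,1]$, and exponentially decaying. This gives (16). ∎

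For a tuple $j$, define
$$
\Omega(j)=\sum_l\omega(j_l),\qquad P_j(r)=\sum_lj_le^{-|j_l|r},\qquad\Phi_j(\alpha)=\int_0^\infty P_j(r)\,(2\sinh(r/2))^{-\alpha}dr.
$$
Let $I_j=(0,2)$ if $\sigma(j)=0$, and $I_j=(0,1)$ otherwise. The function $\Phi_j$ is analytic on $I_j$. By (15),
$$
\Omega(j)=-\gamma\,\Phi_j(\alpha)\quad\text{if }\sigma(j)=0. \tag{17}
$$

**Lemma 5.** *There is a set $\mathcal N\subset(0,2)$ of Hausdorff dimension zero, containing 1, with the following property. For every $\alpha\in(0,2)\setminus\mathcal N$ and $p\ge1$, there are $c,\beta>0$ such that*
$$
|\Phi_j(\alpha)|\ge c\,\langle j\rangle^{-\beta}
$$
*for all admissible $j\in\mathbb Z^p$ with $\alpha\in I_j$.*

The entries $\pm1$ are allowed here, although $\omega(\pm1)=0$.

**Proof.** Fix $p$ and an admissible $j\in\mathbb Z^p$, and put $J=\langle j\rangle$. Since $j$ is admissible,
$$
P_j(r)=\sum_{l=1}^qc_le^{-n_lr},
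$$
with $1\le q\le p$, distinct integers $1\le n_l\le J$, and nonzero integers $c_l$. By Rolle's theorem, $P_j$ has at most $p-1$ real zeros. Let $r_1,\dots,r_d$, with $d\le p-1$, be the points of $(0,\infty)$ where it changes sign.

*Step 1: an interval where $P_j$ is not small.* The numbers $x_l=e^{-n_l/J}$ lie in $[e^{-1},1)$ and are at least $1/(eJ)$ apart. Write $\prod_{l\ge2}(x-x_l)=\sum_{m=0}^{q-1}a_mx^m$. Then $\sum|a_m|\le2^{p}$, and
$$
\sum_{m=0}^{q-1}a_mP_j\Big(\frac{m+1}J\Big)=c_1x_1\prod_{l\ge2}(x_1-x_l).
$$
Hence $|P_j(m/J)|\gtrsim J^{1-p}$ for some $1\le m\le p$.

Since $|P_j'|\le pJ^2$, we have $|P_j|\gtrsim J^{1-p}$ on a subinterval of $[1/J,p+1]$ of length $\gtrsim J^{-p-1}$. Let $I$ be its middle third. The distance from $I$ to each $r_l$ is then $\gtrsim J^{-p-1}$.

*Step 2: some derivative of $\Phi_j$ is not small.* The function $\Lambda(r)=-\log(2\sinh(r/2))$ satisfies $\Lambda'\le-\frac12$. Define the polynomial
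$$
\mathcal P(x)=\prod_{l=1}^d\frac{x-\Lambda(r_l)}{1+|\Lambda(r_l)|}.
$$
The absolute values of its coefficients sum to at most 1. We have
$$
\mathcal P(\partial_\alpha)\Phi_j=\int_0^\infty P_j(r)\,\mathcal P(\Lambda(r))\,e^{\alpha\Lambda(r)}dr,
$$
and this integrand does not change sign.

On $I$ we have $-C\le\Lambda\le\log J$. Thus $e^{\alpha\Lambda}\gtrsim1$ on $I$, and for $r\in I$,
$$
\frac{|\Lambda(r)-\Lambda(r_l)|}{1+|\Lambda(r_l)|}\ge\frac{|\Lambda(r)-\Lambda(r_l)|}{1+|\Lambda(r)|+|\Lambda(r)-\Lambda(r_l)|}\gtrsim J^{-p-2}.
$$
Restricting the integral to $I$ gives, with $b=2p+(p-1)(p+2)$,
$$
\max_{0\le m\le p-1}|\Phi_j^{(m)}(\alpha)|\ge c_pJ^{-b}\qquad(\alpha\in I_j). \tag{18}
$$

*Step 3: sublevel sets.* Let $K$ be a compact interval with rational endpoints, contained in $(0,1)$ or in $(1,2)$. Consider the admissible $j$ with $K\subset I_j$.

We have $|P_j|\le pJ$, and also $|P_j(r)|\le pJ^2r$ if $\sigma(j)=0$. Hence $|\Phi_j^{(m)}|\le C_{p,K}J^2$ on $K$ for $m\le p$. By (18), we can divide $K$ into $O(J^{b+2})$ intervals, on each of which $|\Phi_j^{(m)}|\ge c_pJ^{-b}/2$ for one fixed $m\le p-1$.

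Let $\beta>b$ and let $J$ be large. Consider the set $\{|\Phi_j|\le J^{-\beta}\}$ inside one of these intervals. It is empty if $m=0$. If $m\ge1$, then $\Phi_j$ has at most $m$ intervals of monotonicity there, so the set consists of at most $m$ intervals. If one of them has length $\ell$, an $m$-th finite difference across it gives
$$
\tfrac12c_pJ^{-b}(\ell/m)^m\le2^mJ^{-\beta}.
$$
Thus $\{\alpha\in K:|\Phi_j(\alpha)|\le J^{-\beta}\}$ is covered by $O(J^{b+2})$ intervals of length $O(J^{-(\beta-b)/p})$.

*Step 4: the exceptional set.* Let $\mathcal N_{p,K}$ be the set of $\alpha\in K$ such that, for every β, we have $|\Phi_j(\alpha)|\le\langle j\rangle^{-\beta}$ for infinitely many of these $j$. There are $O(J^{p-1})$ tuples with $\langle j\rangle=J$. Given $\delta>0$, the series
$$
\sum_JJ^{p+b+1}J^{-\delta(\beta-b)/p}
$$
converges for large β. Hence $\mathcal N_{p,K}$ has zero δ-dimensional Hausdorff measure for every $\delta>0$.

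Let $\mathcal N$ be the union of $\{1\}$, the countably many sets $\mathcal N_{p,K}$, and the zeros of all $\Phi_j$ with $j$ admissible. These zeros form a countable set, by analyticity and (18). The set $\mathcal N$ has the required properties. ∎

## 4. Multilinear forms

Let $p\ge2$, and let $F$ be a symmetric function on $\{j\in\mathbb Z^p:\sigma(j)=0\}$. We identify it with the form $F(u)=\sum_{\sigma(j)=0}F(j)\hat u_j$. For $k\in\mathbb Z^{p-2}$, put
$$
F_k(n)=F(n,-n-\sigma(k),k).
$$
For $m,\mu\ge0$, we write $F\in\mathcal S_p(m,\mu,L)$ if, for all $n$ and $k$,
$$
|\Delta^\ell F_k(n)|\lesssim\langle k\rangle^{\mu+\ell}\,(|n|+\langle k\rangle)^{m-\ell},\qquad 0\le\ell\le L. \tag{19}
$$
We use two elementary facts.

* **(S1)** By the Leibniz rule, the pointwise product of coefficients in $\mathcal S_p(m,\mu,L)$ and $\mathcal S_p(m',\mu',L)$ lies in $\mathcal S_p(m+m',\mu+\mu',L)$.
* **(S2)** The bound (19) implies $|F(j)|\lesssim\langle j\rangle^{m+\mu}$. Conversely, this last bound implies (19) in any region $|n|\le C_0\langle k\rangle$.

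### 4.1. Division by small divisors

For $j\in\mathbb Z^p$ with $\sigma(j)=0$, set $R_p(j)=1/\Omega(j)$ if $j$ is admissible, and $R_p(j)=0$ otherwise. The next lemma includes the assertion that these denominators do not vanish.

**Lemma 6.**

**(a)** *For every $\alpha\in(0,2)$ and every $L$, we have $R_3\in\mathcal S_3(0,0,L)$ and $R_4\in\mathcal S_4(0,2,L)$.*

**(b)** *If $\alpha\notin\mathcal N$, then for all $p\ge3$ and $L$ there is $\nu\ge0$ such that $R_p\in\mathcal S_p(0,\nu,L)$.*

**Proof.** Fix $k$, write $\sigma=\sigma(k)$, and let $|n|\ge C_0\langle k\rangle$ with $C_0$ large. Then $(n,-n-\sigma,k)$ is admissible if and only if $k$ is. So in this region $(R_p)_k$ vanishes unless $k$ is admissible. For admissible $k$ it equals $1/\Theta$, where
$$
\Theta(n)=\omega(n)-\omega(n+\sigma)+\Omega(k).
$$
Treat $n$ as a real variable. By (16), $|\Theta^{(\ell)}(n)|\lesssim|\sigma||n|^{\alpha-1-\ell}$ for $\ell\ge1$. The chain rule then gives the implication
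$$
|\Theta|\gtrsim\langle k\rangle^{-\beta}+|\sigma||n|^{\alpha-1}
\quad\Longrightarrow\quad
|\partial_n^\ell(1/\Theta)|\lesssim\langle k\rangle^\beta|n|^{-\ell}\quad(\ell\ge0). \tag{20}
$$

**(a)** For positive integers $a,b$, (16) gives
$$
\omega(a+b)-\omega(a)-\omega(b)=\int_0^a\!\!\int_0^b\omega''(x+y)\,dy\,dx\gtrsim1.
$$
Hence $|\Omega(j)|\gtrsim1$ for admissible zero-sum triples. Applying the inequality twice gives the same bound for quadruples with three entries of one sign.

Up to sign and order, the remaining admissible quadruples are $(a,b,-c,-d)$ with $a+b=c+d$ and $1\le a<c\le d<b$. For these,
$$
\Omega(j)=\int_0^{c-a}\!\!\int_0^{d-a}\omega''(a+x+y)\,dy\,dx\gtrsim b^{-2}.
$$
Thus $|R_3|\lesssim1$ and $|R_4|\lesssim\langle j\rangle^2$. By (S2), it remains to treat $|n|\ge C_0\langle k\rangle$ with $k$ admissible.

Write $k=(k_1,k_2)$, with the convention $k_2=0$ if $p=3$. Then $\sigma\ne0$, and
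$$
\Theta(n)=-\sigma\int_0^1\big[\omega'(n+\theta\sigma)-\omega'(-k_2+\theta\sigma)\big]d\theta.
$$
The function $\omega'$ is even and increasing on $[0,\infty)$. Also $|n+\theta\sigma|\ge|n|/2$ and $|-k_2+\theta\sigma|\le\langle k\rangle$. Therefore
$$
|\Theta|\ge|\sigma|\int_{\langle k\rangle}^{|n|/2}\omega''(\xi)\,d\xi\gtrsim|\sigma|\big(\langle k\rangle^{\alpha-1}+|n|^{\alpha-1}\big).
$$
If $p=3$, then $|\sigma|=\langle k\rangle$, and (20) applies with $\beta=0$. If $p=4$, it applies with $\beta=1$. This proves (a), including the case α = 1.

**(b)** Choose β so that Lemma 5 holds for all lengths at most $p$. We claim that the hypothesis of (20) holds for admissible $k$ and $|n|\ge C_0\langle k\rangle^A$, provided $A$ and $C_0$ are large. There are three cases.

* If $\sigma=0$, then $\Theta=\Omega(k)$. The claim follows from (17) and Lemma 5.
* If $\sigma\ne0$ and $\alpha>1$, then (16) gives $|\Theta|\ge c|\sigma||n|^{\alpha-1}-C\langle k\rangle^\alpha$. It suffices to take $A\ge\alpha/(\alpha-1)$.
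* If $\sigma\ne0$ and $\alpha<1$, then ω differs by a linear function from $\tilde\omega(\xi)=-\gamma\xi\int_0^\infty e^{-|\xi|r}g\,dr$. Since $g\le r^{-\alpha}$, we have $|\tilde\omega'(\xi)|\lesssim|\xi|^{\alpha-1}$. The linear function cancels in Θ, so
$$\Theta=-\gamma\Phi_k(\alpha)+O(|\sigma||n|^{\alpha-1}).$$
By Lemma 5, it suffices to take $A\ge(\beta+1)/(1-\alpha)$.

In the remaining region $|n|\lesssim\langle k\rangle^A$, (17) and Lemma 5 give, for $\ell\le L$,
$$
|\Delta^\ell(R_p)_k(n)|\lesssim\langle k\rangle^{A\beta}\lesssim\langle k\rangle^{A(\beta+L)}(|n|+\langle k\rangle)^{-\ell}.
$$
So we can take $\nu=A(\beta+L)$. ∎

### 4.2. Differentiation along the nonlinearity

For $q\ge2$, define
$$
(\mathcal L_qF)(u)=dF(u)\big[V_{q-1}(u)u_x+B_q(u)\big].
$$
This is a form of degree $p+q-1$, with symmetric coefficient
$$
(\mathcal L_qF)(j)=p\binom{p+q-1}{q}^{-1}\sum_{|I|=q}F\big(\sigma(j_I),j_{I^c}\big)\,X_q(j_I). \tag{21}
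$$
The sum runs over subsets $I$ of $\{1,\dots,p+q-1\}$. The next lemma shows that $\mathcal L_q$ does not raise the order $2s$.

**Lemma 7.** *If $F\in\mathcal S_p(2s,\mu,L)$ and $1\le L\le2s$, then $\mathcal L_qF\in\mathcal S_{p+q-1}(2s,\mu+2,L-1)$.*

**Proof.** By (21), $|\mathcal L_qF(j)|\lesssim\langle j\rangle^{2s+\mu+1}$. By (S2), it therefore suffices to consider $j=(n,n',k)$ with $n'=-n-\sigma(k)$ and $|n|\ge C_0\langle k\rangle$. Let $\ell\le L-1$. We must bound $\Delta^\ell$ of (21) by $\langle k\rangle^{\mu+2+\ell}|n|^{2s-\ell}$. We sort the terms according to $I\cap\{1,2\}$.

*(i) $I$ contains neither 1 nor 2.* The term equals $F_{\tilde k}(n)X_q(j_I)$ for a tuple $\tilde k$ with $\langle\tilde k\rangle\lesssim\langle k\rangle$. The second factor is independent of $n$ and is $O(\langle k\rangle)$. The bound follows from (19).

*(ii) $I$ contains both 1 and 2.* All arguments of $F$ are then $O(\langle k\rangle)$. The term and its differences are bounded by a constant times
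$$
\langle k\rangle^{2s+\mu}|n|\le\langle k\rangle^{\mu+1+\ell}|n|^{2s-\ell},
$$
where we used $\ell\le2s-1$.

*(iii) $I$ contains exactly one of 1 and 2.* We add the terms $I=\{1\}\cup I'$ and $I=\{2\}\cup I'$. Let $k'=j_{I'}$, let $k''$ consist of the remaining entries of $k$, and put $\sigma'=\sigma(k')$ and $f=F_{k''}$. By the symmetry of $F$, the sum of the two terms is
$$
f(n+\sigma')X_q(n,k')+f(n)X_q(n',k').
$$
By (13), this equals
$$
\frac iq\,v_{q-1}(k')\Big[n\big(f(n+\sigma')-f(n)\big)-\sigma(k)f(n)\Big]+f(n+\sigma')\,r_q(n,k')+f(n)\,r_q(n',k').
$$
The quantity $f(n+\sigma')-f(n)$ is a signed sum of $O(\langle k\rangle)$ first differences of $f$. Since $\ell+1\le L$, we get
$$
\big|\Delta^\ell\big[n\big(f(n+\sigma')-f(n)\big)\big]\big|\lesssim\langle k\rangle^{\mu+2+\ell}|n|^{2s-\ell}.
$$
The other terms satisfy the required bound by (13), (19) and the Leibniz rule. ∎

### 4.3. Sobolev estimates

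**Lemma 8.** *Let $F\in\mathcal S_p(2s,\mu,1)$ and $s\ge s_0\ge\mu+3$. For smooth $u$ and $v$,*
$$
\begin{aligned}
|F(u)|&\lesssim\|u\|_{s_0}^{p-2}\|u\|_s^2,\\
|dF(u)[v]|&\lesssim\|u\|_{s_0}^{p-2}\|u\|_s\|v\|_s+\|u\|_{s_0}^{p-3}\|u\|_s^2\|v\|_{s_0},\\
|dF(u)[vu_x]|&\lesssim\|u\|_{s_0}^{p-1}\|u\|_s\|v\|_s+\|u\|_{s_0}^{p-2}\|u\|_s^2\|v\|_{s_0}.
\end{aligned}
$$
*The last term of the second line is absent when $p=2$.*

**Proof.** For a zero-sum tuple, let $J$ be the largest and κ the third largest of the numbers $\langle j_l\rangle$. Set $\kappa=1$ if there are only two entries. The two largest numbers are comparable.

Consider a multilinear form with coefficients $O(J^{2s}\kappa^{\mu+2})$. By Young's inequality, it is bounded by a sum of products of two $H^s$ norms and the $H^{\mu+3}$ norms of the other arguments. By (19) and symmetry, $|F(j)|\lesssim J^{2s}\kappa^\mu$. This gives the first two estimates.

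For the third, symmetrize in the copies of $u$:
$$
dF(u)[vu_x]=i\sum_{m+\sigma(j)=0}M(m,j)\,\hat v_m\hat u_j,\qquad M(m,j)=\sum_{l=1}^pj_l\,F(j+m\mathbf e_l),
$$
where $\mathbf e_l$ are the coordinate vectors. Let $J$ and κ now refer to the tuple $(m,j)$. It suffices to prove $|M|\lesssim J^{2s}\kappa^{\mu+2}$.

If $J\le C_0\kappa$, this follows from $|M|\lesssim J^{2s+\mu+1}$. Otherwise two entries are comparable to $J$ and the others are at most κ. Up to symmetry there are two cases.

*The large entries are $m$ and $j_1$.* The term $l=1$ is $O(J\kappa^{2s+\mu})$, hence $O(J^{2s}\kappa^{\mu+1})$. Each other term is also $O(J^{2s}\kappa^{\mu+1})$.

*The large entries are $j_1$ and $j_2$.* Each term with $l\ge3$ is $O(J^{2s}\kappa^{\mu+1})$. With $f=F_{(j_3,\dots,j_p)}$, the terms $l=1,2$ add up to
$$
j_1\big(f(j_1+m)-f(j_1)\big)+(j_1+j_2)f(j_1).
$$
Since $|m|+|j_1+j_2|\lesssim\kappa$, this is $O(J^{2s}\kappa^{\mu+2})$ by (19). ∎

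## 5. Proof of Theorem 2

### 5.1. Local theory

**Lemma 9.** *There is $r_1>0$ such that the following holds for every $s\ge3$. If $u^0\in H_0^s$ and $\|u^0\|_3\le r_1$, then (5) has a solution*
$$u\in C([-1,1];H^s_0)\cap C^1([-1,1];H^{s-2})$$
*with $u(0)=u^0$ and $\|u(\tau)\|_3\le2r_1$. Any two solutions $u,v$ bounded by $4r_1$ in $H_0^3$ satisfy*
$$
\|u(\tau)-v(\tau)\|_0\le e^{C|\tau|}\|u(0)-v(0)\|_0. \tag{22}
$$

**Proof.** The difference $d=u-v$ solves
$$
d_\tau=i\omega(D)d+V(u)d_x+(V(u)-V(v))v_x+B(u)-B(v).
$$
Here $i\omega(D)$ is skew-adjoint and $V$ is real. Integration by parts and (8) give (22).

For existence, project (5) onto the modes $0<|n|\le m$. Apply Lemma 8 to $F(u)=\|u\|_s^2$, with $\mu=0$ and $s_0=3$. Together with (8), it shows that the solutions of the projected equation satisfy
$$
\Big|\frac d{d\tau}\|u\|_s^2\Big|\le C_s\|u\|_3\|u\|_s^2,
$$
uniformly in $m$. Using this with $s=3$, choose $r_1$ so that, for data of size at most $2r_1$, the $H^3$ norm at most doubles on $[-1,1]$. Then $\|u(\tau)\|_s\le e^{C_s|\tau|}\|u^0\|_s$ for every $s\ge3$.

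By the Arzelà–Ascoli theorem, a subsequence converges in $C([-1,1];H^{s'})$ for all $s'<s$. The limit is a solution that is weakly continuous in $H^s$ and obeys the same bounds. These bounds imply strong continuity in $H^s$ at $\tau=0$. Restarting at any other time and using (22) gives strong continuity there. The equation gives the $C^1$ regularity. ∎

Since $r_1$ is independent of $s$, smooth data give smooth solutions.

### 5.2. The modified energy

Let α and $N$ be as in Theorem 1, with $\mathcal N$ from Lemma 5. By Lemma 6, there are exponents $\nu_p\ge0$ such that $R_p\in\mathcal S_p(0,\nu_p,N)$ for $3\le p\le N+1$. We take $\nu_3=0$ and $\nu_4=2$. Define
$$
\mu_2=0,\qquad\mu_p=\mu_{p-1}+2+\nu_p,\qquad s_0=\mu_{N+1}+3.
$$
These numbers do not depend on $s$, and $s_0\ge N$. For $N=3$ we get $\mu_3=2$, $\mu_4=6$ and $s_0=9$.

**Proposition 10.** *Let $s\ge s_0$. Let $e:\mathbb Z\to\mathbb R$ be even, with $|\Delta^\ell e(n)|\le C_e\langle n\rangle^{2s-\ell}$ for $0\le\ell\le N$. There is a polynomial functional $E$ such that, along smooth zero-mean solutions of (5) that are small in $H^{s_0}$,*
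$$
\Big|E(u)-\sum_ne(n)|\hat u_n|^2\Big|\lesssim\|u\|_{s_0}\|u\|_s^2,\qquad\Big|\frac d{d\tau}E(u)\Big|\lesssim\|u\|_{s_0}^N\|u\|_s^2. \tag{23}
$$
*The constants depend on $e$ only through $C_e$.*

**Proof.** Set $E_2(n,-n)=e(n)$, so that $E_2\in\mathcal S_2(2s,0,N)$. For $3\le p\le N+1$, define recursively
$$
G_p=\sum_{m=2}^{p-1}\mathcal L_{p-m+1}E_m,\qquad E_p(j)=i\,R_p(j)\,G_p(j).
$$
By Lemma 7, (S1) and induction, $E_p\in\mathcal S_p(2s,\mu_p,N+2-p)$. In particular, Lemma 8 applies to every $E_p$.

We claim that $E_p(-j)=E_p(j)$. This holds for $p=2$. Suppose it holds in all degrees below $p$. Then (14) and (21) give
$$
G_p(-j)=-G_p(j)\quad\text{if $j$ has no zero entry.}
$$
The function $R_p$ is odd and vanishes on tuples with a zero entry. Hence $E_p$ is even, which proves the claim.

If $j$ is paired, then $-j$ is a permutation of $j$. Since $G_p$ is symmetric and odd, it vanishes on paired tuples without zero entries. Together with the definition of $R_p$, this gives
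$$
i\,\Omega(j)E_p(j)+G_p(j)=0\quad\text{for every $j$ without zero entries.} \tag{24}
$$
Tuples with a zero entry do not contribute to the forms, because $u$ has zero mean.

Let $E=\sum_{p=2}^{N+1}E_p$. The first bound in (23) follows from Lemma 8.

The form $dE_p(u)[i\omega(D)u]$ has coefficient $i\Omega E_p$, which vanishes for $p=2$. By (24), all terms of degree at most $N+1$ in $dE(u)[X(u)]$ cancel. What remains is
$$
\frac d{d\tau}E(u)=\sum_{p=2}^{N+1}dE_p(u)\big[V_{\ge N+2-p}(u)\,u_x+B_{\ge N+3-p}(u)\big].
$$
By Lemma 8 and (8), each term is $O(\|u\|_{s_0}^N\|u\|_s^2)$. ∎

### 5.3. Conclusion

First let $u^0$ be smooth. On a time interval containing $0$ on which $\|u\|_{s_0}\le2\varepsilon$, (23) gives
$$
\Big|\sum_ne(n)\big(|\hat u_n(\tau)|^2-|\hat u_n(0)|^2\big)\Big|\le C(\varepsilon+\varepsilon^N|\tau|)\sup\|u\|_s^2, \tag{25}
$$
where the supremum is over that interval. We apply (25) three times.

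1. Take $s=s_0$ and $e(n)=\langle n\rangle^{2s_0}$. If $\varepsilon_0$ and $c$ are small, we get $\|u(\tau)\|_{s_0}^2\le2\varepsilon^2$ for $|\tau|\le c\varepsilon^{-N}$. This improves the assumed bound. By continuity and Lemma 9, the solution exists and is smooth on $[-T,T]$, with $\|u\|_{s_0}\le2\varepsilon$.
2. Take $e(n)=\langle n\rangle^{2s}$. After decreasing $\varepsilon_0$ and $c$, we can absorb the right side of (25). This gives $\sup\|u\|_s\le2\|u^0\|_s$.
3. Fix τ and take $e(n)=\pm\langle n\rangle^{2s-N}$, with the sign of $|\hat u_n(\tau)|^2-|\hat u_n(0)|^2$. This weight is even because $u$ is real, and $C_e$ is independent of the signs. We obtain the last estimate of Theorem 2.

For general $u^0\in H_0^s$, apply this to the Fourier truncations of $u^0$. By (22) and interpolation, the corresponding solutions converge in $C([-T,T];H^{s'})$ for every $s'<s$. The limit solves (5) and satisfies the stated estimates by Fatou's lemma. By Lemma 9 and uniqueness, it is continuous with values in $H^s$. ∎

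## 6. Proof of Theorem 1

Let $s\ge s_*:=s_0+2$. In particular $s\ge11$.

We use the following standard facts [18]. For $s>3/2$, the orientation-preserving $H^s$ diffeomorphisms of $\mathbb T$ form a topological group. For $0\le s'\le s$, the composition $f\circ\chi\in H^{s'}$ depends continuously on $f\in H^{s'}$ and on the $H^s$ diffeomorphism χ, jointly. By linearity in $f$, it follows that $\|f\circ\chi\|_{s'}\le C\|f\|_{s'}$ for χ near the identity.

**Step 1: initial data.** Let $Z_0=(1+h_0)e^{ix}$, and let $2\pi\lambda_0$ be its length. Then $\lambda_0=1+O(\varepsilon)$, and
$$\chi(x)=\lambda_0^{-1}\int_0^x|Z_0'(x')|\,dx'$$
is $O(\varepsilon)$-close to the identity in $H^s$. The curvature $k_0=\operatorname{Im}(Z_0''\overline{Z_0'})/|Z_0'|^3$ equals $1+O(\varepsilon)$ in $H^{s-2}$.

The constant-speed parametrization $z^0=Z_0\circ\chi^{-1}$ therefore has
$$
u^0=(\lambda_0k_0-1)\circ\chi^{-1}\in H_0^{s-2},\qquad\|u^0\|_{s-2}\lesssim\varepsilon.
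$$
Theorem 2 gives a solution of (5) with $\|u(\tau)\|_{s-2}\lesssim\varepsilon$ for $|\tau|\le c\varepsilon^{-N}$.

**Step 2: reconstruction of the curve.** Define λ, φ and $z$, in this order, by integrating (4) in τ from the data of $z^0$. This makes sense for λ because $W_x-(1+u)U$ is independent of $x$.

By (5), $\phi_x=1+u$. By (4),
$$
\partial_\tau(\lambda e^{i\phi})=\partial_x\big((W+iU)\lambda e^{i\phi}\big)=\partial_\tau z_x,
$$
so $z_x=\lambda e^{i\phi}$. The curve is closed, because $z^0$ and $z_\tau$ are periodic. It is simple, because $|w(x,y)|\gtrsim|y|$ for $|y|\le\pi$ and small $u$. By §2.1, it moves according to (1) in the time
$$
t=\frac{2\pi}{c_\alpha}\int_0^\tau\lambda(\tau')^\alpha\,d\tau'. \tag{26}
$$

**Step 3: area and centroid are conserved.** Let $\mathcal D(t)$ be the enclosed domain. Put $\zeta(x,y)=z(x)-z(y)$ and $\mathcal J(x,y)=\operatorname{Im}(z'(x)\overline{z'(y)})$. For smooth $f$, (1) gives
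$$
\frac d{dt}\int_{\mathcal D(t)}f\,dA=-\frac{c_\alpha}{2\pi}\iint_{\mathbb T^2}f(z(x))\,|\zeta|^{-\alpha}\mathcal J\,dx\,dy.
$$
For $f=1$, this vanishes because $\mathcal J$ is antisymmetric.

For $f(z)=z$, symmetrization turns the double integral into $\frac12\iint\zeta|\zeta|^{-\alpha}\mathcal J$. Now $\mathcal J$ is the Jacobian of $\zeta:\mathbb T^2\to\mathbb R^2$, and every smooth two-form on $\mathbb R^2$ is exact. Stokes' theorem gives
$$\iint_{\mathbb T^2}\zeta\,(|\zeta|^2+\delta)^{-\alpha/2}\mathcal J\,dx\,dy=0\qquad(\delta>0).$$
Letting δ → 0, by dominated convergence, shows that the centroid is conserved.

**Step 4: return to the radial graph.** Write $\phi=x+\frac\pi2+\vartheta(\tau)+\partial_x^{-1}u$, and let $z_*(\tau)$ be the mean of $z$. Then
$$
z=z_*+\lambda e^{i\vartheta}\big(e^{ix}+\varrho\big),\qquad\varrho=\partial_x^{-1}\Big(ie^{ix}\big(e^{i\partial_x^{-1}u}-1\big)\Big),\qquad\|\varrho\|_s\lesssim\varepsilon.
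$$
In particular, $z$ is continuous in time with values in $H^s$.

By Green's formula, the enclosed area is $\pi\lambda^2(1+O(\varepsilon))$ and the centroid is $z_*+O(\lambda\varepsilon)$. Step 3 now gives
$$\lambda=1+O(\varepsilon),\qquad z_*=O(\varepsilon)$$
on the whole time interval. By (26), this interval contains $|t|\le c'\varepsilon^{-N}$.

It follows that $ze^{-i(x+\vartheta)}=1+O(\varepsilon)$ in $H^s$. Hence $\arg z-\vartheta$ is a diffeomorphism that is $O(\varepsilon)$-close to the identity in $H^s$. The curve is the radial graph of
$$
h=(|z|-1)\circ(\arg z)^{-1}.
$$
By the composition facts above, $h$ is continuous in time with values in $H^s$, and $\|h(t)\|_s\lesssim\varepsilon$. It is $C^1$ in $(t,x)$ and solves (2), since the normal velocity does not depend on the parametrization.

**Step 5: uniqueness.** Let $\tilde h\in C([-T,T];H^s)$ be another classical solution with the same data. The set of times at which $\tilde h=h$ is closed. Near any such time, $\tilde h$ is small in $H^s$.

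After the substitution $y\mapsto x+y$, the integrand in (2) and its first six $x$-derivatives are $O(|y|^{1-\alpha})$. Thus $\tilde h$ is $C^1$ in time with values in $C^6$, and the derivation in §2.1 applies to it. It produces a solution of (4) and (5) with the same data as ours at that time. By (22), the two functions $u$ agree nearby. By (4) and (26), so do λ, φ, $z$ and the time change.

The set of times at which $\tilde h=h$ is therefore also open, and so $\tilde h=h$. ∎

**Remark.** Lemma 6(a) does not extend to five waves for all α. For $j=(2,2,10,-7,-7)$ we have $\Phi_j(\alpha)\to1$ as α → 0. Since $P_j'(0)=-10$, we also have $\Phi_j(\alpha)\to-\infty$ as α → 2. So this admissible tuple is resonant for some α. We do not know whether the lifespan $\varepsilon^{-3}$ can be improved for such α, or for α = 1.

## References

1. M. Berti, S. Cuccagna, F. Gancedo, S. Scrobogna, *Paralinearization and extended lifespan for solutions of the α-SQG sharp front equation*, Adv. Math. 460 (2025), 110034; arXiv:2310.15963.
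2. R. Montalto, F. Murgante, S. Scrobogna, *Quadratic lifespan for the sublinear α-SQG sharp front problem*, arXiv:2402.06364.
3. F. Gancedo, *Existence for the α-patch model and the QG sharp front in Sobolev spaces*, Adv. Math. 217 (2008).
4. D. Chae, P. Constantin, D. Córdoba, F. Gancedo, J. Wu, *Generalized surface quasi-geostrophic equations with singular velocities*, Comm. Pure Appl. Math. 65 (2012).
5. S. Chen, Y. Sun, *On SQG patches with $H^2$ regularity*, arXiv:2611.31923.
6. Z. Hassainia, T. Hmidi, N. Masmoudi, *KAM theory for active scalar equations*, arXiv:2110.08615.
7. J. Gómez-Serrano, A. D. Ionescu, J. Park, *Quasiperiodic solutions of the generalized SQG equation*, arXiv:2303.03992.
8. D. Córdoba, J. Gómez-Serrano, A. D. Ionescu, *Global solutions for the generalized SQG patch equation*, arXiv:1705.10842.
9. M. Berti, J.-M. Delort, *Almost global solutions of capillary-gravity water waves equations on the circle*, UMI Lecture Notes, Springer, 2018.
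10. M. Berti, A. Maspero, F. Murgante, *Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence*, arXiv:2212.12255.
11. F. Murgante, E. Roulley, S. Scrobogna, *Long-time dynamics for the Kelvin–Helmholtz equations close to circular vortex sheets*, Arch. Ration. Mech. Anal. 250 (2026), 32.
12. T. Y. Hou, J. S. Lowengrub, M. J. Shelley, *Removing the stiffness from interfacial flows with surface tension*, J. Comput. Phys. 114 (1994).
13. A. Kiselev, X. Luo, *The α-SQG patch problem is illposed in $C^{2,\beta}$ and $W^{2,p}$*, arXiv:2306.04193.
14. J.-M. Delort, *Long-time Sobolev stability for small solutions of quasi-linear Klein–Gordon equations on the circle*, Trans. Amer. Math. Soc. 361 (2009).
15. E. Faou, B. Grébert, *Quasi-invariant modified Sobolev norms for semi linear reversible PDEs*, Nonlinearity 23 (2010), 429–443.
16. Á. Castro, D. Córdoba, F. Zheng, *The lifespan of classical solutions for the inviscid Surface Quasi-geostrophic equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 38 (2021), 1583–1603.
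17. D. Bambusi, B. Grébert, *Birkhoff normal form for partial differential equations with tame modulus*, Duke Math. J. 135 (2006).
18. H. Inci, T. Kappeler, P. Topalov, *On the regularity of the composition of diffeomorphisms*, Mem. Amer. Math. Soc. 226 (2013), no. 1062.
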